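\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theoremA}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title{Whitehead torsion and stable tame isomorphism of dg algebras\\[1ex]
\large Torsion de Whitehead et isomorphismes stablement mod\'er\'es de dg-alg\`ebres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a quasi-isomorphism of finite cell dg algebras comes from a stable tame isomorphism if and only if its Whitehead torsion vanishes. This classifies the stable tame types inside each quasi-isomorphism type. Over a field, it implies that stably isomorphic cell algebras are stably tame isomorphic. We also give arbitrarily large families of Legendrian knots with the same classical invariants whose Chekanov--Eliashberg algebras are quasi-isomorphic but pairwise not stably isomorphic.

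\medskip
\noindent{\bf R\'esum\'e.}
Un quasi-isomorphisme entre dg-alg\`ebres cellulaires finies provient d'un isomorphisme stablement mod\'er\'e si et seulement si sa torsion de Whitehead est nulle. Cette obstruction distingue des n\oe uds legendriens qui ont les m\^emes invariants classiques et des alg\`ebres de Chekanov--Eliashberg quasi-isomorphes.
\end{abstract}

\section*{Abridged version}

Fix a commutative ring $k$. A \emph{cell algebra} is a dg $k$-algebra freely generated by finitely many elements, the differential of each lying in the subalgebra generated by its predecessors. Two cell algebras are \emph{stably tame isomorphic} if, after adjoining pairs of generators $x,y$ with $\partial y=x$, they differ by elementary changes of generators. Chekanov \cite{Chekanov} proved that the dg algebra of a Legendrian knot is an isotopy invariant up to this relation.

Stably tame isomorphic algebras are quasi-isomorphic. They also have the same Euler characteristic, that is, the number of even generators minus the number of odd ones. We solve the problem of determining what else the relation remembers. To a cell algebra $B$ we attach an abelian group $\Wh(B)$, made of acyclic based bimodules. To a quasi-isomorphism $f:A\to B$ we attach the class $\tau(f)\in\Wh(B)$ of the cone of its Jacobian.

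\begin{theoremA}
A quasi-isomorphism $f$ of cell algebras is the composite of a stabilization, a tame isomorphism and a destabilization if and only if $\tau(f)=0$. Moreover, for every $N$ there are $N$ Legendrian knots in $\mathbb{R}^3$ with the same smooth type, Thurston--Bennequin number and rotation number, whose Chekanov--Eliashberg algebras over $\F_2$ are quasi-isomorphic and pairwise not stably tame isomorphic.
\end{theoremA}

The complete statements are Theorems \ref{main} and \ref{knots}. The acyclic case of the classification is due to Dimitroglou Rizell \cite{DR}. Our method comes from Tabuada's model structure on dg categories \cite{Tabuada}. Stabilizations are the one-object versions of the pushouts of his generating trivial cofibrations $R(n)$, and we control cell attachments by his filtration by word length. The model structure shows that a trivial cofibration is a \emph{retract} of a possibly infinite stabilization. The torsion is the obstruction to replacing this by a finite statement without retracts.

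\section{Preliminaries}

All algebras are associative and unital over the commutative ring $k$, and $\otimes$ means $\otimes_k$. They are graded by a fixed group $\Gamma$, which is $\Z$ or $\Z/2d$. Differentials have degree $-1$.

A \emph{cell algebra} is a dg algebra with a distinguished finite set of homogeneous free generators, which can be ordered so that $\partial x_j\in k\langle x_1,\dots,x_{j-1}\rangle$. Two cell algebras are \emph{quasi-isomorphic} if there is a quasi-isomorphism from one to the other. Since they are cofibrant and fibrant, zigzags give the same relation, and the direction does not matter.

Choose positive integer weights for the generators, each $x_j$ being heavier than every word of $\partial x_j$. Then $\partial$ lowers weights, so a cell algebra is a semifree complex of $k$-modules. Consequently, a quasi-isomorphism of cell algebras is a $k$-linear homotopy equivalence, and so are its tensor powers.

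An \emph{extension} of $A$ is a cell algebra $B=A\langle V\rangle$ whose generators are those of $A$ together with a set $V$, and which contains $A$ as a dg subalgebra. It is an \emph{acyclic extension} if $A\to B$ is a quasi-isomorphism. Let $g:A\to A'$ be any dg morphism between cell algebras. The pushout $g_*B=A'\langle V\rangle$ is an extension of $A'$. When $g$ is itself an extension, we also write it $A'\sqcup_AB$.

An \emph{elementary automorphism} of the graded algebra underlying $B$ sends one generator $v$ to $uv+w$ and fixes the others. Here $u\in k^\times$, and $w$ is an element of degree $|v|$ in the subalgebra on the other generators. An isomorphism of dg algebras is \emph{tame} if, as a graded map, it is a composite of elementary automorphisms and of a bijection between the sets of generators. As in \cite{Chekanov}, nothing is required of the differential at the intermediate steps. An isomorphism between extensions of $A$ is \emph{tame over $A$} if these steps can be chosen to fix the generators of $A$. The functor $g_*$ takes isomorphisms tame over $A$ to isomorphisms tame over $A'$.

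A \emph{stabilization} of $A$ is an extension
\[
SA=A\langle x_1,y_1,\dots,x_r,y_r\rangle,\qquad \partial y_j=x_j,
\]
with generators of arbitrary degrees. We write $\iota:A\to SA$ for the inclusion, and $\pi:SA\to A$ for the projection which kills the new generators. The algebras $A$ and $B$ are \emph{stably isomorphic} if there is a dg isomorphism $\varphi:SA\to S'B$ between stabilizations. They are \emph{stably tame isomorphic} if $\varphi$ can be chosen tame. Both are equivalence relations. We call a morphism $A\to B$ \emph{simple} if it equals $\pi\varphi\iota$ for some tame $\varphi:SA\to S'B$.

\section{Main theorem}

Let $A$ be a cell algebra. A \emph{cell bimodule} is a dg $A$-bimodule $M=A\otimes kV\otimes A$ with a distinguished finite homogeneous basis $V$, which can be ordered so that $\partial v_j$ lies in the sub-bimodule spanned by $v_1,\dots,v_{j-1}$. Direct sums, shifts, cones and base changes $g_*M$ carry the evident bases. We call $M$ \emph{trivial} if it is a direct sum of bimodules with basis $x,y$ and $\partial y=x$. \emph{Tame} isomorphisms of cell bimodules are defined as for algebras, with $w$ in the sub-bimodule spanned by the other basis elements.

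The tensor algebra $T_A(M)$ is an extension of $A$. The functor $T_A$ takes direct sums to coproducts $\sqcup_A$, trivial bimodules to stabilizations, and tame isomorphisms to isomorphisms tame over $A$.

Let $\Wh(A)$ be the set of classes $[M]$ of acyclic cell bimodules, where $[M]=[N]$ if there is a tame isomorphism $M\oplus E\cong N\oplus E'$ with $E$ and $E'$ trivial. Direct sum makes it a commutative monoid. For a quasi-isomorphism $\alpha$ of cell bimodules, put $\tau(\alpha)=[\Cone(\alpha)]$.

Let $\Omega_A$ be the kernel of the multiplication $A\otimes A\to A$, and put $\delta a=a\otimes1-1\otimes a$. Then $\Omega_A$ is a cell bimodule, with basis the elements $\delta x$ for $x$ a generator. A morphism $f:A\to B$ has a Jacobian
\[
df:f_*\Omega_A\longrightarrow\Omega_B,\qquad \delta x\longmapsto\delta f(x).
\]
If $f$ is an extension, $df$ is the inclusion of a part of the basis, and we denote its cokernel by $\Omega_{B/A}$. We shall see that $\Wh(B)$ is a group, and that $df$ is a quasi-isomorphism whenever $f$ is one. In that case the \emph{torsion} of $f$ is
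\[
\tau(f)=\tau(df)\in\Wh(B).
\]

\begin{theorem}\label{main}
Let $A$ and $B$ be cell algebras.
\begin{enumerate}
\item[(i)] A quasi-isomorphism $f:A\to B$ is simple if and only if $\tau(f)=0$.
\item[(ii)] Up to stable tame isomorphism, the cell algebras quasi-isomorphic to $A$ are the $T_A(M)$, for $[M]\in\Wh(A)$. The algebras $T_A(M)$ and $T_A(N)$ are stably tame isomorphic if and only if
\[
[N]=u_*[M]-\tau(u)
\]
for some quasi-isomorphism $u:A\to A$.
\item[(iii)] If $k$ is a field, every isomorphism of cell algebras is simple. Hence stably isomorphic cell algebras are stably tame isomorphic.
\item[(iv)] Suppose that $\Gamma=\Z$, that the generators of $A$ have degree $\geq0$, and that $H=H_0(A)$ admits a ring homomorphism to a field. Then
\[
\Wh(A)\cong K_1(H\otimes H^{op})/k^\times.
\]
\end{enumerate}
\end{theorem}

For instance, let $k$ be a field or $\Z$, let $\Gamma=\Z$, and let $A$ be generated in positive degrees. Then $\Wh(A)=0$, so every cell algebra quasi-isomorphic to $A$ is stably tame isomorphic to $A$.

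\begin{remark}
For algebras with zero homology, the Euler characteristic is a complete stable tame invariant \cite[Corollary 2.2]{DR}. We know of no earlier general classification, and of no earlier example in which quasi-isomorphic cell algebras with equal Euler characteristics were shown not to be stably tame isomorphic. Both equivalence relations are studied from the point of view of decidability in \cite{MR}.

Theorem \ref{main} is modelled on Whitehead's theorem for finite complexes \cite{Whitehead}, and Lemmas \ref{formal} and \ref{connective} adapt standard arguments from that theory \cite{Cohen}. The related existence problem, a Wall obstruction for dg categories, is treated by Efimov, see \cite{Efimov}. Lemma \ref{filtration} follows the pushout argument of \cite{Tabuada}. Lemma \ref{cone} uses the cylinder formula of Baues and Lemaire \cite{BL}. Lemma \ref{field} is a graded form of Gersten's theorem on free algebras \cite{Gersten}. The central new step is Lemma \ref{linear}, which needs no boundedness or completeness assumption.
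\end{remark}

\begin{lemma}\label{filtration}
\begin{enumerate}
\item[(a)] An acyclic cell bimodule $M$ is contractible, and $T_A(M)$ is an acyclic extension of $A$.
\item[(b)] Let $g:A\to A'$ be a quasi-isomorphism. For every extension $B$ and every cell bimodule $M$, the maps $B\to g_*B$ and $M\to g_*M$ are quasi-isomorphisms. So is the Jacobian of $g$.
\item[(c)] Every acyclic extension $B$ of $A$ has a dg retraction $B\to A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By induction on the basis, the complex of morphisms from a cell bimodule to an acyclic bimodule is acyclic. Thus $M$ is contractible. So is the second summand of $T_A(M)=A\oplus(M\otimes_AT_A(M))$.

(b) By induction we may assume that $B=A\langle v\rangle$. The words containing $v$ at most $m$ times span a subcomplex. These subcomplexes form an exhaustive filtration, with subquotients $A\otimes(kv\otimes A)^{\otimes m}$. The same holds for $g_*B$. On the $m$-th subquotient, our map is a shift of the quasi-isomorphism $g^{\otimes(m+1)}$. This proves the claim for $B$. For $M$, filter by the basis and use $g\otimes g$. Finally, $\Omega_A\to\Omega_{A'}$ is a quasi-isomorphism by the five lemma, and it is the composite of $\Omega_A\to g_*\Omega_A$ with the Jacobian.

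(c) Form $D$ by adjoining to $A$ generators $x_b,y_b$ with $\partial y_b=x_b$, one pair for each homogeneous $b\in B$. As in (a), $A\to D$ is a quasi-isomorphism. So the surjection $D\to B$ over $A$ given by $y_b\mapsto b$ has acyclic kernel. We construct a section $\sigma$ over $A$, one generator $v$ at a time. If $\tilde v$ lifts $v$, then $\sigma(\partial v)-\partial\tilde v$ is a cycle of the kernel. Write it as $\partial w$ with $w$ in the kernel, and put $\sigma(v)=\tilde v+w$. The composite of $\sigma$ with the projection $D\to A$ is a retraction.
\end{proof}

By (a), every morphism $g:A\to A'$ induces an additive map $g_*:\Wh(A)\to\Wh(A')$.

\begin{lemma}\label{formal}
\begin{enumerate}
\item[(a)] Let $M$ be an acyclic cell bimodule, and let $M'$ be an acyclic dg sub-bimodule spanned by part of the basis. Then $[M]=[M']+[M/M']$.
\item[(b)] Tame isomorphisms of cell bimodules have zero torsion. The monoid $\Wh(A)$ is a group, with $-[M]=[M[1]]$.
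\item[(c)] For quasi-isomorphisms of cell bimodules, $\tau(\beta\alpha)=\tau(\beta)+\tau(\alpha)$. For quasi-isomorphisms of cell algebras, $\tau(gf)=\tau(g)+g_*\tau(f)$.
\item[(d)] An acyclic extension $A\to B$ has torsion $[\Omega_{B/A}]$. Simple morphisms are quasi-isomorphisms with zero torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $M''=M/M'$ and use the basis to write $M=M'\oplus M''$ as a graded bimodule. The component $M''\to M'$ of the differential is a cycle in an acyclic complex of morphisms. So it equals $\partial h-h\partial$ for some $h$ of degree $0$. Then $(m',m'')\mapsto(m'+hm'',m'')$ is a tame isomorphism from $M$ to the direct sum of dg bimodules.

(b) The cone of a tame isomorphism is tamely isomorphic to the cone of an identity. The ordered basis filters the latter with trivial subquotients, so its class is zero by (a). For acyclic $M$, applying (a) to $M\subset\Cone(1_M)$ gives $[M]+[M[1]]=0$.

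(c) Let $Z$ be the cone of the natural map $\Cone(\alpha)\to\Cone(\beta\alpha)$. By (a) and (b), $[Z]=\tau(\beta\alpha)-\tau(\alpha)$. On the other hand, $Z$ contains $\Cone(\beta)$, and the quotient is the cone of an identity. So $[Z]=\tau(\beta)$. The second formula follows from the chain rule $d(gf)=dg\circ g_*(df)$.

(d) The cone of the Jacobian of an extension contains the cone of an identity, with quotient $\Omega_{B/A}$. This gives the first claim. In particular $\tau(\iota)=0$, and then $\tau(\pi)=0$ because $\pi\iota=1$. The Jacobian of an elementary automorphism sends $\delta v$ to $u\,\delta v+\delta w$, where $\delta w$ is in the span of the other basis elements. So it is elementary. The chain rule holds for maps of graded algebras, hence the Jacobian of a tame isomorphism is tame. Now apply (b) and (c).
\end{proof}

This proves the necessity of the condition in Theorem \ref{main}(i). We turn to its sufficiency.

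\begin{lemma}\label{descent}
Let $i:A\to B$ be an acyclic extension with retraction $r$. Every extension $C$ of $B$ is tamely isomorphic over $B$ to $B\sqcup_Ar_*C$. The maps $i_*$ and $r_*$ are inverse isomorphisms between $\Wh(A)$ and $\Wh(B)$.
\end{lemma}

\begin{proof}
We first find an extension $X$ of $A$ and an isomorphism $\varphi:i_*X\to C$ tame over $B$, by induction on the number of generators. Suppose this is done for $C$, and consider $C\langle v\rangle$. By Lemma \ref{filtration}(b), the composite $X\to i_*X\to C$ is a quasi-isomorphism. So $\partial v=\varphi(z)+\partial w$ for a cycle $z\in X$ and an element $w\in C$. Adjoin to $X$ a generator $v'$ with $\partial v'=z$, and extend $\varphi$ by $v'\mapsto v-w$. The extended map is a dg isomorphism, tame over $B$.

Applying $r_*$ to $\varphi$ gives an isomorphism $X\cong r_*C$ tame over $A$. Hence $C\cong i_*X\cong i_*r_*C$ tamely over $B$, as claimed.

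The same induction shows that every cell $B$-bimodule is tamely isomorphic to some $i_*M$. If it is acyclic, so is $M$, by Lemma \ref{filtration}(b). Thus $i_*$ is surjective on Whitehead groups. We conclude since $r_*i_*=1$.
\end{proof}

\begin{lemma}\label{cone}
Let $B=A\langle V\rangle$ be any extension with a dg retraction $r:B\to A$, and put $M=r_*\Omega_{B/A}$. There are an extension $C$ of $B$ and an isomorphism $\varphi:SA\to C$, tame over $A$, such that
\[
\pi\varphi^{-1}|_B=r\qquad\text{and}\qquad r_*C=T_A(M[1]).
\]
\end{lemma}

\begin{proof}
Let $C=B\langle sV\rangle$, with one new generator $sv$ of degree $|v|+1$ for each $v\in V$. Extend $v\mapsto sv$ to the linear map $s:B\to C$ which vanishes on $A$ and satisfies
\[
s(bb')=s(b)\,r(b')+(-1)^{|b|}\,b\,s(b').
\]
Extend $\partial$ to a derivation of $C$ by
\[
\partial(sv)=v-r(v)-s(\partial v).
\]
The two maps $\partial s+s\partial$ and $1-r$ from $B$ to $C$ satisfy the rule $\theta(bb')=\theta(b)r(b')+b\,\theta(b')$. They vanish on $A$ and agree on $V$, so they are equal. Hence
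\[
\partial^2(sv)=(1-r)\partial v-\partial s\partial v=s\partial^2v=0.
\]

Order $V=\{v_1,\dots,v_n\}$ so that $\partial v_j\in A\langle v_1,\dots,v_{j-1}\rangle$. Then $s(\partial v_j)$ involves only $A$ and the $v_l,sv_l$ with $l<j$. So $C$ is an extension of $B$. For the same reason, the dg morphism over $A$ defined by
\[
\varphi(y_j)=sv_j,\qquad \varphi(x_j)=v_j-r(v_j)-s(\partial v_j)
\]
is a triangular change of generators. It is therefore an isomorphism, tame over $A$.

Extend $r$ to $C$ by killing $sV$. This map kills $\varphi(x_j)$ and $\varphi(y_j)$, so it is $\pi\varphi^{-1}$. Finally, in $r_*C=A\langle sV\rangle$ the term $v-r(v)$ disappears. The differential of $sv$ becomes $-s(\partial v)$ with $r$ applied to all its coefficients. This is the differential of the basis element $s\,\delta v$ of $M[1]$.
\end{proof}

\begin{lemma}\label{linear}
Let $i:A\to B$ be an acyclic extension with retraction $r$, and put $M=r_*\Omega_{B/A}$. Then $[M]=r_*\tau(i)$, and suitable stabilizations of $B$ and of $T_A(M)$ are tamely isomorphic over $A$.
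\end{lemma}

\begin{proof}
The formula follows from Lemma \ref{formal}(d). Apply Lemma \ref{descent} to the extension $C$ of Lemma \ref{cone}. We obtain isomorphisms
\[
B\sqcup_AT_A(M[1])\cong C\cong SA,
\]
tame over $A$. By Lemma \ref{formal}(b), there is a tame isomorphism $E'\cong M[1]\oplus M\oplus E$ with $E$ and $E'$ trivial. Therefore, tamely over $A$,
\[
B\sqcup_AT_A(E')\cong B\sqcup_AT_A(M[1])\sqcup_AT_A(M\oplus E)\cong SA\sqcup_AT_A(M\oplus E).
\]
The first term is a stabilization of $B$, and the last is a stabilization of $T_A(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i) and (ii)]
Let $f:A\to B$ be a quasi-isomorphism. The free product $B\sqcup_kA$ is an extension of $B$, with retraction $(1,f)$. Lemma \ref{cone} provides a cell algebra $C$, which is an extension of both $A$ and $B$, and an isomorphism $\varphi:SB\to C$ tame over $B$. If $j:A\to C$ is the inclusion and $q=\pi\varphi^{-1}$, then $f=qj$. In particular, $j$ is an acyclic extension. Choose a retraction $r$ of $j$, and let $M=r_*\Omega_{C/A}$. By Lemma \ref{linear}, $B$ is stably tame isomorphic to $T_A(M)$. With Lemma \ref{filtration}(a), this proves the first claim of (ii).

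We have $\tau(q)=0$, so $\tau(f)=q_*\tau(j)$. Moreover $q_*$ is bijective by Lemma \ref{descent}. Suppose that $\tau(f)=0$. Then $\tau(j)=0$, hence $[M]=0$. So some stabilization of $T_A(M)$ is tamely isomorphic over $A$ to a stabilization of $A$. By Lemma \ref{linear}, we obtain an isomorphism $S'A\to S''C$ tame over $A$. The composite
\[
A\longrightarrow S'A\longrightarrow S''C\xrightarrow{\ S''\varphi^{-1}\ }S''SB\longrightarrow B
\]
is $qj=f$. Thus $f$ is simple, which proves (i).

For an acyclic cell bimodule $M$, let $i_M:A\to T_A(M)$ be the inclusion and let $r_M$ be the retraction which kills $M$. Since $(r_M)_*\Omega_{T_A(M)/A}=M$, Lemmas \ref{formal} and \ref{descent} give
\[
\tau(i_M)=(i_M)_*[M],\qquad \tau(r_M)=-[M].
\]
If $h:T_A(M)\to T_A(N)$ is simple, then $u=r_Nhi_M$ has torsion $u_*[M]-[N]$. Conversely, if $u$ has this torsion, then $i_Nur_M$ has torsion
\[
(i_N)_*\bigl([N]+\tau(u)-u_*[M]\bigr)=0,
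\]
so it is simple by (i). This completes the proof of (ii).
\end{proof}

\begin{lemma}\label{field}
Let $k$ be a field, and let $\alpha$ be an isomorphism of cell $A$-bimodules. Then $\alpha\oplus1_E$ is tame for some trivial $E$. In particular, $\tau(\alpha)=0$.
\end{lemma}

\begin{proof}
Forget the differentials, and work with based finitely generated free graded right modules over $R=A\otimes A^{op}$. Call an isomorphism of degree $0$ \emph{good} if its sum with the identity of some such module is tame. Trivial bimodules supply basis elements of all degrees, so it suffices to show that every isomorphism is good.

Good isomorphisms are closed under composition and inversion. They are also closed under conjugation by any isomorphism $W$. Indeed, $W\oplus W^{-1}$ is tame by Whitehead's identity
\[
\begin{pmatrix}0&-W^{-1}\\W&0\end{pmatrix}=
\begin{pmatrix}1&-W^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\W&1\end{pmatrix}
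\begin{pmatrix}1&-W^{-1}\\0&1\end{pmatrix}.
\]
Killing the generators of $R$ shows that isomorphic free modules have equally many basis elements in each degree. So we need only treat automorphisms. Over $k$ they are good, by Gaussian elimination.

Let $\Lambda$ be a finitely generated free graded $k$-algebra, possibly $k$ itself, over which all automorphisms are good. We prove the same over $\Lambda\otimes k\langle x_1,\dots,x_n\rangle$. Two applications of this step give the lemma.

We use the fact that a graded submodule of a finitely generated free graded $\Lambda$-module has a homogeneous basis. To see it, order the monomials by length and then lexicographically. Among the leading monomials of elements of the submodule, keep those of which no proper prefix is a leading monomial. For each one kept, choose a homogeneous element of the submodule with that leading monomial. Reduction of leading terms shows that these elements form a basis.

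Let $U$ be an automorphism of $P\otimes k\langle x_1,\dots,x_n\rangle$, with $P$ free over $\Lambda$. Its constant term in the $x_i$ is an automorphism of $P$, so we may assume that this term is $1$. We now apply Higman's trick:
\[
\begin{pmatrix}1&b\\0&1\end{pmatrix}
\begin{pmatrix}U&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-c&1\end{pmatrix}
=\begin{pmatrix}U-bc&b\\-c&1\end{pmatrix}.
\]
With one new basis element of suitable degree, this replaces a term $bc$ of length at least $2$ in the $x_i$ by two shorter nonconstant terms. After finitely many steps, $U=1-\sum N_i\otimes x_i$, where the $N_i$ are homogeneous endomorphisms of a larger $P$.

The inverse of $U$ is the geometric series, which must be finite. So all sufficiently long products of the $N_i$ vanish. Let $P_j$ be the common kernel of the products of length $j$. Then $0=P_0\subset P_1\subset\cdots$ reaches $P$, and $N_iP_j\subset P_{j-1}$. Each $P_j/P_{j-1}$ embeds in a finite sum of shifts of $P$, so it has a homogeneous basis. Lifting these bases gives a homogeneous basis of $P$, necessarily finite, in which all the $N_i$ are strictly triangular. Thus $U$ is conjugate to a unitriangular matrix, and it is good.
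\end{proof}

\begin{lemma}\label{connective}
Under the hypotheses of Theorem \ref{main}(iv), put $\Lambda=H\otimes H^{op}$. Then $\Wh(A)\cong K_1(\Lambda)/k^\times$.
\end{lemma}

\begin{proof}
The algebra $R=A\otimes A^{op}$ is nonnegatively graded, with $H_0(R)=\Lambda$. If $M$ is an acyclic cell bimodule, then $M\otimes_R\Lambda$ is a finite contractible complex of based free $\Lambda$-modules. Its classical torsion defines a homomorphism $t:\Wh(A)\to K_1(\Lambda)/k^\times$.

Conversely, lift $U\in GL_n(\Lambda)$ to a matrix $\widetilde U$ over $R_0$. This is a quasi-isomorphism $R^n\to R^n$. Two lifts are homotopic, so their cones are isomorphic by a unitriangular map. By Lemma \ref{formal}, $U\mapsto\tau(\widetilde U)$ induces a homomorphism $K_1(\Lambda)/k^\times\to\Wh(A)$. It is a section of $t$, and it remains to show that it is surjective.

Let $M$ be acyclic, with basis in degrees between $d$ and $D\geq d+2$. A basis element $v$ of degree $d$ is a cycle, so $v=\partial w$. Add a trivial summand with basis $x,y$, where $|x|=d+1$, and replace $x$ by $x'=x+w$. Ordering by degree shows that the result is a cell bimodule. The elements $v,x'$ span a trivial sub-bimodule. The quotient has class $[M]$, and in its basis $v$ has been replaced by $y$, of degree $d+2$.

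By repeating this, we bring the basis into two consecutive degrees. Then $M$ is a shift of the cone of a matrix $\widetilde U$ over $R_0$ which is invertible over $\Lambda$. This matrix is square, because $\Lambda$ maps to a field. Hence $[M]=\pm\tau(\widetilde U)$.
\end{proof}

Part (iii) of Theorem \ref{main} follows from (i) and Lemma \ref{field}, applied to the Jacobian of an isomorphism. Part (iv) is Lemma \ref{connective}. The theorem is proved.

\section{Application to Legendrian knots}

From now on $k=\F_2$. For $m,n\geq0$, let $L_{m,n}$ be the Legendrian link in the standard contact $\mathbb{R}^3$ with the following front. We read it from left to right, and number the strands from the top.
\begin{enumerate}
\item Two left cusps I and II create the strands $1,2$ and $3,4$. The strands $2,3$ then cross at a point $a$.
\item Two left cusps III and IV appear between the second and third strands. Their strands occupy the positions $3,4$ and $5,6$ out of eight.
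\item The strands $4,5$ cross at a point $b$. Then the strands $2,3$ cross at a point $g$.
\item The four lowest strands, renumbered $1,\dots,4$, follow the pure braid
\[
(\sigma_2\sigma_1^2\sigma_2)^m\,(\sigma_2\sigma_3^2\sigma_2)^n\,\sigma_2^2,
\]
where $\sigma_i$ is a crossing of the strands $i,i+1$. We call each of the $m+n$ parenthesized factors a \emph{block}, and we call the last two crossings $p$ and $q$.
\item Four right cusps $c_1,\dots,c_4$, listed downwards on one vertical line, join the strands in adjacent pairs.
\end{enumerate}
After step 3, the eight strands come from the cusps I, III, II, IV, III, IV, I, II. So the right cusps join them into a single knot. The values $2,1,1,0,0,-1,1,0$ on these strands define an integer Maslov potential, so the rotation number is $0$.

The Chekanov--Eliashberg algebra $A_{m,n}$ of $L_{m,n}$ is thus $\Z$-graded. Its generators are the crossings and the right cusps, with
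\[
|a|=|b|=|g|=0,\qquad |p|=-2,\qquad |q|=2,\qquad |c_i|=1.
\]
The four crossings of each block have degrees $-2,-1,1,2$, in this order. The Thurston--Bennequin number equals the Euler characteristic, which is $1$.

\begin{theorem}\label{knots}
\begin{enumerate}
\item[(i)] The smooth knot type of $L_{m,n}$ depends only on $m+n$.
\item[(ii)] The $\Z$-graded dg algebras $A_{m,n}$ are all quasi-isomorphic.
\item[(iii)] If $A_{m,n}$ and $A_{m',n'}$ are stably isomorphic, even as $\Z/2$-graded dg algebras, then $|m-n|=|m'-n'|$.
\end{enumerate}
\end{theorem}

\begin{remark}
The $L_{m,n}$ are twist knots. Legendrian twist knots were classified by Etnyre, Ng and V\'ertesi \cite{ENV}, using convex surfaces and Heegaard Floer invariants. What is new here is that the Chekanov--Eliashberg algebra separates these knots, although no invariant of its quasi-isomorphism type can do so. The complex used in the proof is the bilinearized complex of Bourgeois and Chantraine \cite{BC}, with one extra generator.
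\end{remark}

We begin with (i). The braid of step 4, closed by $c_3$ and $c_4$, is a rational tangle. Up to isotopy fixing the endpoints, a rational tangle is determined by its slope \cite{Conway}. The braid group on four strands acts on slopes through $PSL_2(\Z)$, by
\[
\sigma_1,\sigma_3\longmapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\sigma_2\longmapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
\]
Both kinds of block have the same image, namely that of $\sigma_1^{-2}$. So the tangle depends only on $m+n$, which proves (i).

We compute the differential by Ng's description for fronts whose right cusps lie on one vertical line \cite[Section 2]{Ng}. It counts embedded discs which run from a left cusp to the given generator and have convex corners at crossings. Cutting the discs along vertical lines, as in \cite{Sivek}, gives the following recursion. On each vertical line, let $Y_{ij}$, for $i<j$, be the sum of the words of corners of the half-discs on its left which end between the strands $i$ and $j$.
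\begin{itemize}
\item A left cusp inserts two indices $i,i+1$. The only new nonzero entry is $Y_{i,i+1}=1$.
\item A crossing $z$ of the strands $i,i+1$ has $\partial z=Y_{i,i+1}$. After it, the new matrix has $Y'_{i,i+1}=0$ and, for $j<i$ and $l>i+1$,
\begin{align*}
Y'_{j,i}&=Y_{j,i+1}+Y_{j,i}\,z, & Y'_{j,i+1}&=Y_{j,i},\\
Y'_{i+1,l}&=Y_{i,l}+z\,Y_{i+1,l}, & Y'_{i,l}&=Y_{i+1,l}.
\end{align*}
The other entries do not change.
\item A right cusp $c$ joining the strands $i,i+1$ has $\partial c=1+Y_{i,i+1}$.
\end{itemize}
Ordering the generators from left to right shows that $A_{m,n}$ is a cell algebra.

After step 3 we find $Y_{12}=ag$ and $Y_{34}=gb$, and these entries do not change afterwards. So $a,b,g,c_1,c_2$ generate a dg subalgebra $B_0$, with
\[
\partial a=\partial b=\partial g=0,\qquad \partial c_1=1+ag,\qquad \partial c_2=1+gb.
\]
In the homology of $B_0$, the class of $g$ has a left inverse and a right inverse. Hence $a$ and $b$ represent the same unit.

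At the same stage, the matrix $Y^0$ of the four lowest strands, renumbered, has $Y^0_{12}=b$, $Y^0_{34}=a$ and no other nonzero entry. The remaining differentials depend only on this matrix and on the braid. For $m=n=0$ we obtain $A_{0,0}=B_0\langle p,q,c_3,c_4\rangle$, with
\[
\partial p=\partial q=0,\qquad \partial c_3=1+b(1+pq),\qquad \partial c_4=1+(1+qp)a.
\]
Let $X$ and $X'$ be the extensions $B_0\langle e_1,e_2,e_3,e_4\rangle$, with generators of degrees $-2,-1,1,2$, in which $\partial e_1=\partial e_3=0$ and
\[
X:\ \ \partial e_2=be_1,\ \ \partial e_4=e_3b;\qquad\qquad
X':\ \ \partial e_2=e_1a,\ \ \partial e_4=ae_3.
\]

\begin{lemma}\label{normal}
The algebra $A_{m,n}$ is tamely isomorphic to the coproduct $A'_{m,n}$, over $B_0$, of $A_{0,0}$ with $m$ copies of $X$ and $n$ copies of $X'$. This coproduct is an acyclic extension of $A_{0,0}$.
\end{lemma}

\begin{proof}
Since $a$ and $b$ are units in homology, $X$ and $X'$ are tensor algebras of acyclic cell bimodules. By Lemma \ref{filtration}(a), any coproduct of copies of them is an acyclic extension of $B_0$, and remains an acyclic extension after base change. This gives the second claim.

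Let $B_j$ be generated by $B_0$ and the crossings of the first $j$ blocks. Let $r_j:B_j\to B_0$ be the algebra map which kills these crossings. We prove the following by induction on $j$.
\begin{itemize}
\item The algebra $B_j$ is tamely isomorphic over $B_0$ to a coproduct of copies of $X$ and $X'$, one for each of these blocks.
\item The map $r_j$ is a dg morphism. It takes the matrix of the four lowest strands after the $j$-th block to $Y^0$.
\end{itemize}
Assume this for $j$. Then $(r_j)_*B_{j+1}$ is computed by running the recursion through one block, starting from $Y^0$. Call the crossings of this block $e_1,\dots,e_4$. For $\sigma_2\sigma_1^2\sigma_2$, the triple $(Y_{12},Y_{13},Y_{23})$ takes the successive values
\[
(b,0,0),\quad(be_1,b,0),\quad(0,0,b),\quad(0,b,e_3b),\quad(b,0,0).
\]
So we obtain $X$. For $\sigma_2\sigma_3^2\sigma_2$, the triple $(Y_{23},Y_{24},Y_{34})$ takes the values
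\[
(0,0,a),\quad(0,a,e_1a),\quad(a,0,0),\quad(ae_3,a,0),\quad(0,0,a).
\]
So we obtain $X'$. By Lemma \ref{descent}, $B_{j+1}$ is tamely isomorphic over $B_j$ to $B_j\sqcup_{B_0}X$ or to $B_j\sqcup_{B_0}X'$, respectively.

Killing the $e_i$ is a dg morphism on $X$ and on $X'$, so $r_{j+1}$ is a dg morphism. Once $z$ and $\partial z$ are set to zero, the rule for a crossing $z$ only interchanges two indices. Each block is a pure braid, so $r_{j+1}$ takes the new matrix to $Y^0$. This completes the induction.

For $j=m+n$ it follows that $(r_j)_*A_{m,n}=A_{0,0}$. A last application of Lemma \ref{descent} gives a tame isomorphism $A_{m,n}\cong B_j\sqcup_{B_0}A_{0,0}$, and hence the first claim.
\end{proof}

This proves Theorem \ref{knots}(ii). For (iii) we need a form of the torsion which does not refer to a chosen quasi-isomorphism.

Let $K=\F_2(\xi)$ be the field of rational functions, and let $A$ be a $\Z/2$-graded cell algebra. An \emph{augmentation} is a unital ring homomorphism $A\to K$ which kills odd elements and boundaries. Given two augmentations $\eps,\eps'$, let $C(\eps,\eps')$ be the $\Z/2$-graded $K$-vector space with a basis element $[x]$ of parity $|x|$ for each generator $x$, and one more odd basis element $\ast$. Extend $x\mapsto[x]$ additively to $A$ by
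\[
[1]=0,\qquad [vw]=\eps'(w)[v]+\eps(v)[w],
\]
and put
\[
d\ast=0,\qquad d[x]=[\partial x]+\bigl(\eps(x)+\eps'(x)\bigr)\ast.
\]
Up to a shift, this complex is the base change of $\Cone(\Omega_A\to A\otimes A)$ along $\eps\otimes\eps':A\otimes A^{op}\to K$.

Suppose that $C=C(\eps,\eps')$ is acyclic. For $i=0,1$, choose a family $\beta_i$ in $C_i$ which $d$ maps to a basis of $d(C_i)$. The Reidemeister torsion is
\[
\rho(\eps,\eps')=\frac{\det(d\beta_1,\beta_0)}{\det(d\beta_0,\beta_1)}\in K^\times,
\]
where the determinants are taken in the given bases of $C_0$ and $C_1$. It does not depend on the $\beta_i$, and no signs occur in characteristic $2$. It is multiplicative in based short exact sequences of acyclic complexes, because such a sequence splits by a unitriangular change of basis. Let $\mathcal{R}(A)\subset K^\times$ be the set of values of $\rho$ on all pairs for which $C(\eps,\eps')$ is acyclic.

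\begin{lemma}\label{invariant}
Stably isomorphic $\Z/2$-graded cell algebras have the same set $\mathcal{R}$.
\end{lemma}

\begin{proof}
By Theorem \ref{main}(iii), it suffices to consider tame isomorphisms and stabilizations. A tame isomorphism $\varphi$ induces a bijection on augmentations. It also induces isomorphisms of complexes
\[
C(\eps\varphi,\eps'\varphi)\longrightarrow C(\eps,\eps'),\qquad [x]\mapsto[\varphi(x)],\quad \ast\mapsto\ast.
\]
The Jacobian of $\varphi$ is tame and $k^\times=\{1\}$. So these isomorphisms have determinant $1$ in each parity, and they preserve $\rho$.

Every augmentation of $A$ extends to $SA$. For any two augmentations of $SA$, the complex of their restrictions to $A$ is a based subcomplex. The quotient is a sum of complexes $[y_j]\mapsto[x_j]$, which are acyclic with torsion $1$. Hence $\mathcal{R}(SA)=\mathcal{R}(A)$.
\end{proof}

\begin{lemma}\label{values}
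We have $\mathcal{R}(A_{m,n})=\{\mu^{m-n}:\mu\in K^\times\}$.
\end{lemma}

\begin{proof}
An augmentation $\eps$ of $A_{0,0}$ amounts to two elements $P=\eps(p)$ and $Q=\eps(q)$ of $K$ with $1+PQ\neq0$. Its other nonzero values on generators are
\[
\eps(a)=\eps(b)=\lambda,\qquad \eps(g)=\lambda^{-1},\qquad\text{where }\lambda=(1+PQ)^{-1}.
\]
Write $P',Q',\lambda'$ for the values attached to $\eps'$. In the basis $[a],[g],[b],[p],[q]$, the vectors $d[c_1],\dots,d[c_4]$ are the rows of
\[
\begin{pmatrix}
1/\lambda'&\lambda&0&0&0\\
0&\lambda'&1/\lambda&0&0\\
0&0&1/\lambda'&\lambda Q'&\lambda P\\
1/\lambda&0&0&\lambda'Q&\lambda'P'
\end{pmatrix}.
\]
Deleting the column of $[q]$ gives the determinant $Q+Q'$. Deleting the column of $[p]$ gives $P+P'$. Moreover,
\[
d[q]=(Q+Q')\ast,\qquad d[p]=(P+P')\ast.
\]
If $Q\neq Q'$, take $\beta_1=([c_1],\dots,[c_4])$ and $\beta_0=([q])$. We see that the complex is acyclic, with torsion $1$. If $P\neq P'$, the same follows with $\beta_0=([p])$. If $\eps=\eps'$, the cycle $\ast$ is not a boundary, so the complex is not acyclic.

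By Lemmas \ref{normal} and \ref{invariant}, we may replace $A_{m,n}$ by $A'_{m,n}$. Every augmentation of $A_{0,0}$ extends to $A'_{m,n}$, by zero on the new generators. For any two augmentations of $A'_{m,n}$, the complex of their restrictions to $A_{0,0}$ is a based subcomplex. The quotient is a direct sum with one term for each block. The term for a copy of $X$ is
\[
[e_2]\mapsto\lambda[e_1],\qquad[e_4]\mapsto\lambda'[e_3].
\]
Since $e_2$ is odd and $e_4$ is even, it is acyclic with torsion $\lambda/\lambda'$. For a copy of $X'$, the roles of $\lambda$ and $\lambda'$ are exchanged.

Thus the whole complex is acyclic exactly when the two restrictions differ, and its torsion is then $(\lambda/\lambda')^{m-n}$. Any $\lambda,\lambda'\in K^\times$ occur in this way: choose distinct nonzero $P,P'$ and solve for $Q,Q'$.
\end{proof}

By Lemma \ref{values}, the $\xi$-adic valuation maps $\mathcal{R}(A_{m,n})$ onto $(m-n)\Z$. With Lemma \ref{invariant}, this proves Theorem \ref{knots}(iii). The knots $L_{N+j,\,N-j}$, for $1\leq j\leq N$, form the family announced at the beginning.

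\end{document}
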